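\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\II}{\mathrm{II}}

\begin{document}
\title[Aspherical convex boundaries]{Aspherical convex boundaries in positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the topology of the boundary of a compact $n$-manifold with positive Ricci curvature and strictly convex boundary. Such a boundary carries a metric of positive scalar curvature if $n=3$, or if the sectional curvature of the manifold is nonnegative. We prove that under the Ricci condition alone this fails in every dimension $n\geq4$, even for simply connected manifolds. The boundary can be diffeomorphic to a flat manifold, or to an aspherical manifold whose fundamental group contains a nonabelian free group. For $n=4$, all six Seifert geometries occur, and so does the Brieskorn sphere $\Sigma(2,3,7)$. The same manifolds are totally geodesic hypersurfaces in closed simply connected manifolds of positive Ricci curvature. The main ingredient is a metric of positive Ricci curvature on the three-sphere with arbitrarily many holes, whose boundaries are round and almost totally geodesic at their own scale.
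\end{abstract}

\maketitle

{\small {\bf Keywords:} positive Ricci curvature; convex boundary; positive scalar curvature; Seifert manifolds; convex cones.}

\section{Introduction}

\subsection{Background and setting of the problem}
Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\geq3$ with nonempty boundary. The second fundamental form of $\partial M$ is $\II(X,Y)=g(\nabla_X\nu,Y)$, where $\nu$ is the outward unit normal, so that $\II>0$ for a Euclidean ball. We consider the conditions
\begin{equation}\label{eq:main}
\Ric>0\quad\text{in }M,\qquad \II>0\quad\text{on }\partial M.
\end{equation}
They arise in constructions of positive Ricci curvature, since by Perelman's gluing theorem \cite{P} two such manifolds can be joined along isometric boundaries. They also give the favorable sign to both curvature terms in the integrated Bochner formula.

In several respects the boundary of a manifold satisfying \eqref{eq:main} resembles a closed manifold of positive Ricci curvature. It is connected, by a theorem of Ichida \cite{I}. If the metric is scaled so that the principal curvatures are at least $1$, then Xia \cite{X} proved that the first nonzero eigenvalue of the Laplacian of $\partial M$ is at least $n-1$. This is exactly the Lichnerowicz bound for an $(n-1)$-manifold with $\Ric\geq n-2$. Kolesnikov and Milman \cite{KM} obtained further Poincar\'e inequalities on convex boundaries, and Wang \cite{W} conjectured the Bishop type bound $|\partial M|\leq|\mathbb{S}^{n-1}|$.

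Under stronger assumptions the resemblance extends to topology. If the sectional curvature of $M$ is nonnegative, the Gauss equation shows that $\partial M$ has positive Ricci curvature. If $n=3$, then \eqref{eq:main} forces $M$ to be a ball, see Fraser and Li \cite{FL}. In general, however, the Gauss equation
\[
R_{\partial M}=R_M-2\Ric(\nu,\nu)+(\tr\II)^2-|\II|^2
\]
gives no sign even for the scalar curvature. The product $D^2\times\mathbb{S}^2$ has a metric satisfying \eqref{eq:main}, so the boundary need not admit positive Ricci curvature. Still, this boundary admits positive scalar curvature, as do the round boundaries used in connected sum constructions \cite{P,Bu}. One is led to the following question.

\smallskip

\textit{If $M$ satisfies \eqref{eq:main}, must $\partial M$ admit some metric of positive scalar curvature? In particular, are flat manifolds excluded as boundaries?}

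\smallskip

To our knowledge, neither a proof nor a counterexample has been given for $n\geq4$. We show that the answer is negative in all these dimensions.

\subsection{Main results}
The boundaries will be built from the following three-manifolds.

\begin{defn}\label{def:Y}
Let $m\geq1$ and let $k_1,\dots,k_m$ be nonzero integers. Let $F$ be the two-sphere with $m$ disjoint open discs removed, let $c_1,\dots,c_m$ be its oriented boundary circles, and let $c_0$ be the circle factor of $\mathbb{S}^1\times F$. We denote by $Y(k_1,\dots,k_m)$ the closed manifold obtained from $\mathbb{S}^1\times F$ by attaching $m$ solid tori, the $i$-th one having meridian $c_0+k_ic_i$.
\end{defn}

Thus $Y(k_1,\dots,k_m)$ is the Seifert manifold over $\mathbb{S}^2$ with unnormalized invariants $(k_1,1),\dots,(k_m,1)$. We write $\mathbb{T}^{j}$ for the $j$-torus, $\mathbb{T}^0$ being a point.

\begin{thm}\label{thm:A}
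Let $n\geq4$, and let $Y=Y(k_1,\dots,k_m)$ be any of the manifolds above. There is a compact simply connected $n$-manifold $M$, with boundary diffeomorphic to $Y\times\mathbb{T}^{n-4}$, such that:
\begin{itemize}
\item[(i)] $M$ carries a metric with positive Ricci curvature and strictly convex boundary;
\item[(ii)] the double of $M$ carries a metric of positive Ricci curvature for which the exchange of the two halves is an isometry.
\end{itemize}
In particular, $Y\times\mathbb{T}^{n-4}$ embeds as a totally geodesic hypersurface in a closed simply connected manifold of positive Ricci curvature.
\end{thm}

Suitable choices of the integers $k_i$ answer the question.

\begin{thm}\label{thm:B}
Let $n\geq4$. The boundaries of compact simply connected $n$-manifolds satisfying \eqref{eq:main} include, up to diffeomorphism:
\begin{itemize}
\item[(i)] a flat manifold;
\item[(ii)] infinitely many manifolds of nonpositive sectional curvature, whose fundamental groups are pairwise nonisomorphic and contain nonabelian free groups.
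\end{itemize}
None of these admits a metric of positive scalar curvature. For $n=4$, the boundaries also include manifolds with each of the geometries
\[
\mathbb{S}^3,\quad \mathbb{S}^2\times\mathbb{R},\quad \mathbb{R}^3,\quad \mathrm{Nil},\quad \mathbb{H}^2\times\mathbb{R},\quad \widetilde{\mathrm{SL}}_2(\mathbb{R}),
\]
and among them the Brieskorn homology sphere $\Sigma(2,3,7)$.
\end{thm}

\begin{rem}
The range $n\geq4$ is optimal by \cite{FL}. The Ricci condition also cannot be replaced by the next stronger intermediate Ricci condition. Indeed, suppose that $\sum_{j=1}^{n-2}\sec(e_0,e_j)\geq0$ for all orthonormal vectors $e_0,\dots,e_{n-2}$. Then a strictly convex boundary has positive Ricci curvature, by the Gauss equation.
\end{rem}

\begin{rem}
The theorems concern the diffeomorphism type of the boundary. We do not claim that the induced metric is flat or nonpositively curved. Nor do we decide whether the torus $\mathbb{T}^{n-1}$ itself, or a hyperbolic manifold, can occur.
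\end{rem}

We now describe the method and its origins. For $n=4$, the double of $M$ is obtained from $\mathbb{S}^1\times\mathbb{S}^3$ by surgery on $m$ circle fibres which lie in the fixed set of a reflection. These surgeries have codimension three. On the fixed set they restrict to Dehn surgeries, which have codimension two and can destroy positive scalar curvature.

Surgery on fibres in positive Ricci curvature goes back to Sha and Yang \cite{SY1,SY2} and Anderson \cite{A}, and was extended to more general gluing data by Wraith \cite{Wr} and Reiser \cite{R}. The difficulty here is the framing. Without the reflection, only the parity of $k_i$ affects the manifold. With the reflection, the full integer has to be realized. Our metric on $D^2\times\mathbb{S}^2$ with framing $k_i$ has a boundary which is only slightly convex, so it can be glued only into a hole which is almost totally geodesic. At least three such holes are needed.

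The key step is therefore Proposition \ref{prop:holes}, which produces any number of these holes in $\mathbb{S}^3$. It is a three-dimensional, reflection invariant analogue of the four-sphere with holes constructed by Perelman \cite{P}. We obtain it by compressing a convex hypersurface of $\mathbb{R}^4$ with conical points, so that the links of the cones have small area, and then rounding the links along long necks. The idea of a neck with slowly varying cross-section is due to Perelman \cite{P}; the form with constant volume element is that of Colding and Naber \cite{CN}. Higher dimensions are reached through circle bundles, as in Gilkey, Park and Tuschmann \cite{GPT}. We prove the equivariant versions of these tools that we need.

Section 2 contains the curvature formulas and the gluing lemma. Section 3 constructs the three-sphere with holes. The four-dimensional examples are obtained in Section 4, and Theorems \ref{thm:A} and \ref{thm:B} are proved in Section 5.

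Throughout, $\II$ refers to the outward normal of the piece under consideration, and $\II\geq a$ means that all principal curvatures are at least $a$. A \emph{reflection} is a smooth involution whose fixed set is a hypersurface dividing the manifold into two halves which are exchanged. We put $\mathbb{S}^1=\mathbb{R}/2\pi\mathbb{Z}$.

\section{Preliminaries}

We use two standard sets of formulas. For a metric $dt^2+g_t$, let $S=\frac12g_t^{-1}g_t'$ be the shape operator of the level sets, where the prime denotes $\partial_t$. For $X,Y$ tangent to a level set,
\begin{equation}\label{eq:collar}
\begin{aligned}
\Ric(\partial_t,\partial_t)&=-\tr S'-\tr S^2,\\
\Ric(\partial_t,X)&=(\operatorname{div}_{g_t}S-d\tr S)(X),\\
\Ric(X,Y)&=\Ric_{g_t}(X,Y)-g_t\big((S'+(\tr S)S)X,Y\big).
\end{aligned}
\end{equation}
Next, let $\vartheta$ be a connection form on a principal circle bundle over $(B,g)$, with curvature $\omega=d\vartheta$, and let $w$ be a positive function on $B$. For the metric $g+w^2\vartheta^2$, a unit vertical vector $U$ and a horizontal vector $X$, O'Neill's formulas \cite[Chapter 9]{Be} give
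\begin{equation}\label{eq:circle}
\begin{aligned}
\Ric(U,U)&=-\frac{\Delta w}{w}+\frac{w^2}{4}|\omega|^2,\\
|\Ric(U,X)|&=\frac{1}{2w^2}\big|\operatorname{div}(w^3\omega)(X)\big|,\\
\Ric(X,X)&=\Ric_g(X,X)-\frac{\nabla^2w(X,X)}{w}-\frac{w^2}{2}|\omega(X,\cdot)|^2.
\end{aligned}
\end{equation}
Here $|\omega|^2=\sum_{i,j}\omega_{ij}^2$ in an orthonormal frame.

The next lemma is Perelman's gluing theorem \cite{P}; see also \cite{BWW}. We give a proof which makes the equivariance evident.

\begin{lem}\label{lem:glue}
Let $M_-$ and $M_+$ be compact Riemannian manifolds with $\Ric>0$, each with an isometric involution. Suppose that some of their boundary components are identified by an equivariant isometry, and that $\II_-+\II_+>0$ there. Then the union carries a smooth invariant metric with $\Ric>0$, which agrees with the given metrics outside an arbitrarily small neighborhood of the identified components.
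\end{lem}

\begin{proof}
Give the union the smooth structure defined by the normal collars. Near the identified components the metric is $dt^2+g_t$, with $t<0$ in $M_-$, and the involution preserves $t$. The family $g_t$ is continuous, and is smooth on each side of $t=0$. Its derivative has the jump
\[
J:=g'_{0+}-g'_{0-}=-2(\II_-+\II_+)<0 .
\]
Let $\varrho_\varepsilon$ be an even mollifier, supported in $[-\varepsilon,\varepsilon]$ and nonincreasing in $|t|$. Convolve $g_t$ with $\varrho_\varepsilon$ in the variable $t$, and return to $g_t$ away from $t=0$ by a fixed cutoff function of $t$. The resulting metric $dt^2+g_t^\varepsilon$ is smooth and invariant. On $\{|t|\geq\varepsilon\}$ it is $C^2$-close to the original metric, so it has $\Ric>0$ there for small $\varepsilon$.

For $|t|\leq\varepsilon$, put $\beta=\int_{-\infty}^t\varrho_\varepsilon$. Then
\begin{align*}
g_t^\varepsilon&=g_0+O(\varepsilon),\\
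(g_t^\varepsilon)'&=(1-\beta)g'_{0-}+\beta g'_{0+}+O(\varepsilon),\\
(g_t^\varepsilon)''&=(1-\beta)g''_{0-}+\beta g''_{0+}+\varrho_\varepsilon J+O(\varepsilon),
\end{align*}
and these expansions may be differentiated tangentially. The expressions \eqref{eq:collar} are affine in $g_t''$ and in the tangential derivatives of $g_t'$, and quadratic in $g_t'$. Writing $\Ric_\pm$ for the one-sided Ricci tensors at $t=0$, we get
\[
\Ric=(1-\beta)\Ric_-+\beta\Ric_+-\frac{\varrho_\varepsilon}{2}\big((\tr_{g^\varepsilon_t}J)\,dt^2+J\big)+O\big(\beta(1-\beta)\big)+O(\varepsilon).
\]
The third term is bounded below by a fixed positive multiple of $\varrho_\varepsilon$. By the monotonicity of the mollifier, $\beta(1-\beta)\leq\min\{\beta,1-\beta\}\leq\varepsilon\varrho_\varepsilon$. Hence the third term absorbs the fourth, and $\Ric>0$ for small $\varepsilon$.
\end{proof}

\begin{lem}\label{lem:strict}
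Let $(M,g)$ be compact, with $\Ric>0$ and $\II\geq0$. Then $M$ has a metric with $\Ric>0$ and $\II>0$ which induces the same metric on $\partial M$. It can be chosen invariant under a given isometric involution of $g$.
\end{lem}

\begin{proof}
Choose an invariant smooth function $\psi$ with $\psi=0$ and $\partial_\nu\psi=1$ on $\partial M$. The metric $e^{2\eta\psi}g$ has the same boundary metric, and its second fundamental form is $\II+\eta g$. Its Ricci curvature is positive for small $\eta>0$.
\end{proof}

\section{A three-sphere with almost totally geodesic holes}

We first change the shape of a cross-section, with a cost that depends only on its area. The group $\mathrm{O}(2)$ acts on $\mathbb{S}^2$ in the standard way, fixing two poles.

\begin{lem}\label{lem:neck}
Let $0<\lambda<\mu$, and let $h$ be an $\mathrm{O}(2)$-invariant metric on $\mathbb{S}^2$ with area $4\pi A$ and Gauss curvature $K_h>\mu^2$. There is an $\mathrm{O}(2)$-invariant metric with $\Ric>0$ on the product of a compact interval with $\mathbb{S}^2$ such that:
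\begin{itemize}
\item[(i)] one boundary component is equivariantly isometric to $(\mathbb{S}^2,h)$ and has $\II>\lambda$;
\item[(ii)] the other is a round sphere of some radius $s$, and has $\II\geq-\mu\sqrt{A}/s$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: a path of metrics with constant area form.}
Write $h=d\ell^2+b(\ell)^2d\chi^2$, and introduce $x\in[-A,A]$ by $dx=b\,d\ell$. With $P=b^2$,
\begin{equation}\label{eq:P}
h=\frac{dx^2}{P(x)}+P(x)\,d\chi^2,\qquad K_h=-\frac12P''(x).
\end{equation}
Near a pole, $x$ and $P$ are smooth functions of the squared distance to that pole, and $x$ has nonzero derivative in this variable. So $P$ is smooth on $[-A,A]$, and
\begin{equation}\label{eq:ends}
P>0\ \text{ in }(-A,A),\qquad P(\pm A)=0,\qquad P'(\pm A)=\mp2 .
\end{equation}
The round metric $h_0$ of radius $\sqrt A$ corresponds to $P_0=(A^2-x^2)/A$.

Conversely, any smooth $P$ satisfying \eqref{eq:ends} defines a smooth metric on this round sphere. Indeed, $P-P_0=P_0^2Q$ with $Q$ smooth, and the metric \eqref{eq:P} equals
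\[
h_0-Q\,\frac{P_0}{P}\,dx^2+Q\,(P_0\,d\chi)^2 ,
\]
where $P_0/P$, $dx$ and $P_0\,d\chi$ are smooth on the sphere. We may thus regard $h$ and $h_0$ as metrics on the same sphere.

Let $\beta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Let $h_\sigma$ be the metric defined by $(1-\beta(\sigma))P_0+\beta(\sigma)P$. All these metrics have area form $dx\,d\chi$. The curvature $1/A$ of $h_0$ is the mean of $K_h$, and the curvature in \eqref{eq:P} is linear in $P$. Therefore
\begin{equation}\label{eq:K}
K_{h_\sigma}\geq K_*:=\min K_h>\mu^2\qquad\text{for all }\sigma\in[0,1].
\end{equation}

\emph{Step 2: the neck.}
Fix $c>0$ with $\mu e^{-c}>\lambda$. For large $L$, consider on $[1,e^L]\times\mathbb{S}^2$ the metric
\[
dt^2+f(t)^2h_{\sigma(t)},\qquad f(t)=\mu\,t^{1-c/L},\qquad\sigma(t)=\frac{\log t}{L}.
\]
Note that $\mu e^{-c}t\leq f\leq\mu t$ and $0<f'\leq\mu$. The shape operator is $S=(f'/f)\mathrm{Id}+E$, where $E=\frac12h_{\sigma}^{-1}\partial_th_{\sigma}$. Since the area form is constant, $\tr E=0$. Moreover,
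\[
|E|+|\nabla^{h_\sigma}E|\leq\frac{C}{Lt},\qquad|\partial_tE|\leq\frac{C}{Lt^2},
\]
with norms taken in $h_\sigma$. Here and in the rest of the proof, constants are independent of $L$ and $t$. For a unit vector $X$ tangent to a level set, \eqref{eq:collar} and \eqref{eq:K} yield
\begin{align*}
t^2\Ric(\partial_t,\partial_t)&=-2t^2\frac{f''}{f}-t^2|E|^2=\frac{2c}{L}+O(L^{-2}),\\
t^2\Ric(\partial_t,X)&=O(L^{-1}),\\
t^2\Ric(X,X)&=t^2\,\frac{K_{h_\sigma}-f'^2}{f^2}+O(L^{-1})\geq\frac{K_*-\mu^2}{\mu^2}+O(L^{-1}).
\end{align*}
The product of the diagonal terms is at least a positive multiple of $L^{-1}$, while the square of the mixed term is $O(L^{-2})$. So $\Ric>0$ when $L$ is large.

\emph{Step 3: the boundary.}
Near both ends $E=0$. The component $t=1$ is round of radius $\mu\sqrt A$, and has principal curvatures $-(1-c/L)\geq-1$. This gives (ii), which is a scale invariant statement. Finally, divide all lengths by $f(e^L)$. The component $t=e^L$ becomes isometric to $h$, with principal curvatures $f'(e^L)=\mu(1-c/L)e^{-c}$. These exceed $\lambda$ for large $L$.
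\end{proof}

Let $\iota$ be the reflection $x_4\mapsto-x_4$ of $\mathbb{S}^3\subset\mathbb{R}^4$. Let $p_1=(1,0,0,0),p_2,\dots,p_m$ be equally spaced points on the circle $\{x_3=x_4=0\}$. Let $Z$ be the manifold obtained from $\mathbb{S}^3$ by removing small open balls centered at these points. The fixed set of $\iota$ in $Z$ is the surface $F$ of Definition \ref{def:Y}.

\begin{prop}\label{prop:holes}
For every $m\geq1$ and $\delta>0$, there are a number $s>0$ and an $\iota$-invariant metric on $Z$ with $\Ric>0$, such that every boundary component is a round sphere of radius $s$ with $\II\geq-\delta/s$.
\end{prop}

\begin{proof}
\emph{Step 1: conical points.}
Near $p_1$ the unit sphere is the graph $x_1=\sqrt{1-|y|^2}$, where $y=(x_2,x_3,x_4)$. Fix a small $t_0>0$, and a smooth function $\zeta$ on $[0,t_0]$ which equals $-t$ near $0$ and vanishes near $t_0$. Replace the graph over $\{|y|\leq t_0\}$ by
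\[
x_1=G(|y|),\qquad G(t)=\sqrt{1-t^2}+\eta\,\zeta(t).
\]
Fix $\eta>0$ so small that $G''<0$. Since $G'(0)=-\eta$, we also have $G'<0$. Hence the new graph has definite second fundamental form for $y\neq0$.

Make the same change at each $p_i$, using rotations of the $(x_1,x_2)$-plane. For small $t_0$ the modified regions are disjoint. We obtain an immersion of $\mathbb{S}^3\setminus\{p_1,\dots,p_m\}$ into $\mathbb{R}^4$ with definite second fundamental form. It is equivariant under these rotations, and under the group $\mathrm{O}(2)$ acting on $(x_3,x_4)$, which contains $\iota$.

\emph{Step 2: compression.}
Compose the immersion with $T_\varepsilon=\operatorname{diag}(1,1,\varepsilon,\varepsilon)$, where $\varepsilon>0$. The symmetries are preserved. A linear isomorphism multiplies the second fundamental form by a nowhere vanishing function. So the induced metric has positive sectional curvature, by the Gauss equation.

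The tangent cone at $p_1$ is the image under $T_\varepsilon$ of the circular cone $\{x_1=-\eta|y|\}$. Its link in the unit sphere is parametrized by
\[
\gamma_\varepsilon(\xi)=\frac{T_\varepsilon(-\eta,\xi)}{|T_\varepsilon(-\eta,\xi)|},\qquad\xi\in\mathbb{S}^2 .
\]
Let $\bar h$ be the induced metric on the link. The cone has two nonzero principal curvatures, of the same sign. Along the link, they are the principal curvatures of the link in $\mathbb{S}^3$. Hence $K_{\bar h}>1$.

The denominator in $\gamma_\varepsilon$ is at least $\eta$. As $\varepsilon\to0$, the maps $\gamma_\varepsilon$ therefore converge in $C^1$ to a map with values in a circle, and the area of $\bar h$ tends to zero. Fix $\varepsilon$ so that this area is less than $\pi\delta^2$. Then fix $\lambda$ and $\mu$ with
\[
1<\lambda<\mu<2,\qquad\mu^2<\min K_{\bar h}.
\]

\emph{Step 3: truncation.}
Write $G(t)=1+tG_1(t)$, where $G_1$ is smooth and $G_1(0)=-\eta$. Near $p_1$, the compressed hypersurface is parametrized by
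\[
(t,\xi)\mapsto p_1+t\,T_\varepsilon(G_1(t),\xi).
\]
The Euclidean distance to $p_1$ is $r=t\,|T_\varepsilon(G_1(t),\xi)|$, and it can replace $t$ as a smooth coordinate up to $t=0$. The parametrization becomes $p_1+r\,\Gamma(r,\xi)$, with $\Gamma$ smooth up to $r=0$ and $\Gamma(0,\cdot)=\gamma_\varepsilon$. Consequently, the region $\{r_0/2\leq r\leq2r_0\}$, dilated by $1/r_0$ about $p_1$, converges smoothly to the corresponding region of the cone as $r_0\to0$.

Remove $\{r<r_0\}$ and its rotated copies. We are left with a copy $Z_0$ of $Z$ with $\Ric>0$. Each boundary component has metric $r_0^2h$, where $h$ is $\mathrm{O}(2)$-invariant and tends smoothly to $\bar h$ as $r_0\to0$. Its principal curvatures, multiplied by $r_0$, tend to $-1$. Writing $4\pi A$ for the area of $h$, we can thus fix $r_0$ so that
\[
K_h>\mu^2,\qquad A<\frac{\delta^2}{4},\qquad\II>-\frac{\lambda}{r_0}\quad\text{on }\partial Z_0 .
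\]

\emph{Step 4: attaching the necks.}
Take the neck of Lemma \ref{lem:neck} for $h$, and multiply its lengths by $r_0$. One of its ends has metric $r_0^2h$ and $\II>\lambda/r_0$. By Lemma \ref{lem:glue}, we can attach a copy of it to each component of $\partial Z_0$, keeping $\Ric>0$ and the invariance under $\iota$. This only adds collars, so the resulting manifold is equivariantly diffeomorphic to $Z$. Its boundary components are round spheres of one common radius $s$, and they satisfy $\II\geq-\mu\sqrt A/s\geq-\delta/s$.
\end{proof}

\section{Seifert boundaries in dimension four}

Write the unit round metric on $\mathbb{S}^2$ as $dz^2+\cos^2z\,d\varphi^2$, with $|z|\leq\pi/2$. We also denote by $\iota$ the reflection $z\mapsto-z$, acting on $\mathbb{S}^2$ and on products with $\mathbb{S}^2$. Let $(t,\theta)$ be polar coordinates on the disc $D^2$.

\begin{lem}\label{lem:cap}
Given integers $k_1,\dots,k_m$, there are $W>0$ and $\delta>0$ with the following property. For each $i$, the manifold $D^2\times\mathbb{S}^2$ has an $\iota$-invariant metric with $\Ric>0$ and $\II\geq2\delta$, whose boundary metric is
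\begin{equation}\label{eq:capboundary}
W^2d\theta^2+dz^2+\cos^2z\,d\varphi_i^2,\qquad\varphi_i:=\varphi+k_i\theta .
\end{equation}
\end{lem}

\begin{proof}
Let $a:[0,\pi/4]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $\pi/4$. For $\tau>0$ and $t\leq\pi/4$, consider
\[
dt^2+\sin^2t\,d\theta^2+\tau^2\Big(dz^2+\cos^2z\,\big(d\varphi+k_ia(t)\,d\theta\big)^2\Big).
\]
This is a smooth $\iota$-invariant connection metric on the trivial $\mathbb{S}^2$-bundle over a spherical cap. The projection is a Riemannian submersion with totally geodesic fibres, and varying $\tau$ is its canonical variation. By \cite[9.70]{Be}, for unit horizontal $X$ and unit vertical $U$,
\[
\Ric(X,X)=1+O(\tau^2),\qquad\Ric(X,U)=O(\tau),\qquad\Ric(U,U)=\tau^{-2}+O(\tau^2).
\]
Fix $\tau$ so small that $\Ric>0$ for all $i$.

Since $k_i$ is an integer, $(\theta,z,\varphi)\mapsto(\theta,z,\varphi_i)$ is a diffeomorphism of $\mathbb{S}^1\times\mathbb{S}^2$. In the new coordinates, the metric near the boundary is the product of a collar of the cap with a round sphere. Hence $\II\geq0$. Apply Lemma \ref{lem:strict}, and divide all lengths by $\tau$. This gives \eqref{eq:capboundary} with $W=1/(\sqrt2\,\tau)$. We let $2\delta$ be the minimum of the principal curvatures of the $m$ boundaries.
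\end{proof}

\begin{prop}\label{prop:four}
For all nonzero integers $k_1,\dots,k_m$, there is a closed four-manifold $X$ with $\Ric>0$ and with an isometric reflection whose fixed set is $Y(k_1,\dots,k_m)$. Each half $M$ of $X$ is obtained from $\mathbb{S}^1\times D^3$ by attaching $m$ two-handles along circles $\mathbb{S}^1\times\{\text{point}\}$. The boundary of the $i$-th cocore is homologous in $\partial M$ to $\pm c_i$.
\end{prop}

\begin{proof}
The parameters are chosen in the following order. First take $W$ and $\delta$ from Lemma \ref{lem:cap}. For this $\delta$, take the metric $g_Z$ and the radius $s$ from Proposition \ref{prop:holes}.

Let $u$ be the solution of $\Delta u=-1$ in $Z$ with $u=0$ on $\partial Z$. It is nonnegative, and it is $\iota$-invariant by uniqueness. For $\eta>0$, equip $\mathbb{S}^1\times Z$ with the metric
\[
W^2s^2(1+\eta u)^2d\theta^2+g_Z .
\]
By \eqref{eq:circle} with $\omega=0$, the Ricci curvature in the circle direction is $\eta/(1+\eta u)>0$. The mixed terms vanish, and the horizontal part is $\Ric_{g_Z}+O(\eta)$. Each boundary component is the product of a circle of radius $Ws$ with a round sphere of radius $s$. Its principal curvatures are those of $\partial Z$, together with $\eta\,\partial_\nu u$. We can therefore fix $\eta$ so that
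\[
\Ric>0\quad\text{in }\mathbb{S}^1\times Z,\qquad\II\geq-\frac{\delta}{s}\quad\text{on }\mathbb{S}^1\times\partial Z .
\]

On the $i$-th boundary sphere of $Z$, the isometry $\iota$ is the reflection in the great circle $c_i$. Choose spherical coordinates $(z,\varphi_i)$ there, such that $c_i=\{z=0\}$ is oriented by increasing $\varphi_i$. Multiply the lengths in the $i$-th manifold of Lemma \ref{lem:cap} by $s$. By \eqref{eq:capboundary}, the coordinates $(\theta,z,\varphi_i)$ define an equivariant isometry from its boundary onto the $i$-th component of $\mathbb{S}^1\times\partial Z$. The sum of the two second fundamental forms is at least $2\delta/s-\delta/s>0$. Lemma \ref{lem:glue} now gives an $\iota$-invariant metric with $\Ric>0$ on the closed manifold
\[
X=(\mathbb{S}^1\times Z)\cup\bigcup_{i=1}^m(D^2\times\mathbb{S}^2)_i .
\]

It remains to identify the topology. The fixed set of $\iota$ consists of $\mathbb{S}^1\times F$ and the solid tori $D^2\times\{z=0\}$. A meridian of the $i$-th solid torus is the boundary curve $\{\varphi=0\}$, that is, $\{\varphi_i=k_i\theta\}$. Its class is $c_0+k_ic_i$. So the fixed set is $Y(k_1,\dots,k_m)$.

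A half of $Z$ is a three-ball, which meets $\partial Z$ in $m$ disjoint hemispheres. A half of $D^2\times\mathbb{S}^2$ is a two-handle $D^2\times\mathbb{S}^2_+$, and it is attached along the product of $\mathbb{S}^1$ with one of these hemispheres. Its cocore is $\{0\}\times\mathbb{S}^2_+$. The boundary of the cocore is the core of the $i$-th solid torus, which is parallel to $c_i$.
\end{proof}

\section{Higher dimensions and proofs of the main theorems}

To raise the dimension we use the following version, with a reflection, of the lifting theorem for circle bundles in \cite{GPT}.

\begin{lem}\label{lem:lift}
Let $X$ be a closed connected manifold with $\Ric>0$, with an isometric reflection $\iota$ whose half is $M$. Let $E\to M$ be a principal circle bundle whose Euler class is nonzero in $H^2(M;\mathbb{R})$. Then the double of $E$ carries a reflection invariant metric with $\Ric>0$.
\end{lem}

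\begin{proof}
Fold $X$ onto $M$, and then collapse a collar of $\partial M$ onto $\partial M$. This gives a smooth $\iota$-invariant map $X\to M$ whose restriction to $M$ is homotopic to the identity. The pullback of $E$ by this map is the double of $E$. The involution $\iota$ lifts to its reflection, which commutes with the circle action.

Choose an invariant connection form $\vartheta_0$ by averaging. The harmonic representative $\omega$ of the class of $d\vartheta_0$ is invariant by uniqueness, and it is not identically zero by hypothesis. Write $\omega-d\vartheta_0=d\alpha$ with $\alpha$ an invariant one-form on $X$. Then $\vartheta=\vartheta_0+\alpha$ is an invariant connection form with curvature $\omega$.

Let $\kappa>0$ be the mean value of $|\omega|^2/4$. Let $v$ be the solution with mean zero of
\[
\Delta v=\tfrac14|\omega|^2-\kappa .
\]
It is invariant as well. Consider the metric $g+w^2\vartheta^2$, with $w=\varepsilon(1+\varepsilon^2v)$. Since $\operatorname{div}\omega=0$, \eqref{eq:circle} gives, for a unit horizontal vector $V$,
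\begin{gather*}
\Ric(U,U)=\kappa\varepsilon^2+O(\varepsilon^4),\qquad\Ric(U,V)=O(\varepsilon^3),\\
\Ric(V,V)=\Ric_g(V,V)+O(\varepsilon^2).
\end{gather*}
Hence $\Ric>0$ for small $\varepsilon$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:A}.}
Appending the pair $1,-1$ to the list $k_1,\dots,k_m$ changes neither the exceptional fibres nor the Euler number of the Seifert fibration. It therefore does not change $Y$, by the classification of Seifert fibrations \cite{S}. Append $n-3$ such pairs. After relabeling, we may assume that
\[
k_1=\dots=k_{n-3}=1,\qquad m>n-3 .
\]

Let $M_0$ be the half given by Proposition \ref{prop:four}. It is homotopy equivalent to a circle with $m$ discs attached by maps of degree one. So $M_0$ is simply connected. The group $H^2(M_0;\mathbb{Z})$ is generated by the classes $d_1,\dots,d_m$ dual to the cocores, with the single relation $d_1+\dots+d_m=0$. In particular, $d_1,\dots,d_{m-1}$ is a basis.

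The restriction of $d_i$ to $Y=\partial M_0$ is Poincar\'e dual to $\pm c_i$. For $i\leq n-3$ we have $k_i=1$, and so $c_i=-c_0$ in $H_1(Y;\mathbb{Z})$. With suitable signs, the classes
\[
e_j=d_j\pm d_{n-3},\qquad1\leq j\leq n-4,
\]
therefore restrict to zero on $Y$. They form part of a basis of $H^2(M_0;\mathbb{Z})$.

For $1\leq j\leq n-4$, let $M_j\to M_{j-1}$ be the principal circle bundle whose Euler class is the pullback of $e_j$. A circle bundle with primitive Euler class over a simply connected base has simply connected total space. By this fact and the Gysin sequence, we find inductively that $M_j$ is simply connected and
\[
H^2(M_j;\mathbb{Z})\cong H^2(M_0;\mathbb{Z})/\langle e_1,\dots,e_j\rangle ,
\]
so that the next Euler class is again primitive. Put $M=M_{n-4}$. It is the principal $\mathbb{T}^{n-4}$-bundle over $M_0$ with classes $e_1,\dots,e_{n-4}$. This bundle is trivial over $Y$, so $\partial M\cong Y\times\mathbb{T}^{n-4}$.

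Assertion (ii) follows from Proposition \ref{prop:four} and $n-4$ applications of Lemma \ref{lem:lift}. The hypersurface $\partial M$ is the fixed set of an isometry, and hence is totally geodesic. Lemma \ref{lem:strict} then gives (i). Finally, $M$ is simply connected and $\partial M$ is connected, so the double is simply connected by van Kampen's theorem. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{thm:B}.}
The geometry of $Y(k_1,\dots,k_m)$ is determined by the Euler characteristic of the base orbifold and by the Euler number, which are
\[
\chi=2-\sum_{i=1}^m\Big(1-\frac1{|k_i|}\Big),\qquad e=\pm\sum_{i=1}^m\frac1{k_i};
\]
see \cite[Theorem 5.3]{S}. The following table contains an example of each of the six possibilities.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|l|l}
 & \quad e=0 & \quad e\neq0\\ \hline
\chi>0 & Y(1,-1):\ \mathbb{S}^2\times\mathbb{R} & Y(1):\ \mathbb{S}^3\\
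\chi=0 & Y(2,-3,-6):\ \mathbb{R}^3 & Y(2,3,6):\ \mathrm{Nil}\\
\chi<0 & Y(q,q,-q,-q),\ q\geq3:\ \mathbb{H}^2\times\mathbb{R} & Y(2,-3,-7):\ \widetilde{\mathrm{SL}}_2(\mathbb{R})
\end{array}
\]
The first homology group of $Y(2,-3,-7)$ has order $42\,|\frac12-\frac13-\frac17|=1$. So this manifold is the Seifert homology sphere $\Sigma(2,3,7)$. Theorem \ref{thm:A} with $n=4$ gives the last assertion.

Now let $n\geq4$ be arbitrary. The manifold $Y(2,-3,-6)\times\mathbb{T}^{n-4}$ admits a flat metric, which proves (i).

The manifolds $Y(q,q,-q,-q)\times\mathbb{T}^{n-4}$, $q\geq3$, admit metrics locally isometric to $\mathbb{H}^2\times\mathbb{R}^{n-3}$. The quotient of the fundamental group by its center is the cocompact Fuchsian group of the sphere with four cone points of order $q$. This group contains a nonabelian free subgroup, which lifts to the fundamental group. The maximal order of its torsion elements is $q$, so different values of $q$ give nonisomorphic groups. This proves (ii).

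By the theorem of Gromov and Lawson \cite{GL}, a closed manifold which admits a metric of nonpositive sectional curvature admits no metric of positive scalar curvature. This applies to all the manifolds in (i) and (ii). \qed

\end{document}
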